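# A fully faithful cochain functor for integral homotopy types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an integral domain $R$ such that singular cochains $X\mapsto C^*(X;R)$ embed nilpotent spaces of finite type fully faithfully in $E_\infty$-rings. The spaces are neither localized nor completed, and the rings carry no binomial structure or trivialization of Frobenius. We classify the coefficient rings $k$ for which cochains are fully faithful into $E_\infty$-$k$-algebras, and we describe the image of the simply connected spaces. We also show that Grothendieck's schematization functor, in Toën's form, is fully faithful over $R$, and that the ordinary integral cochain functor has a left inverse. The key point is that the cofree derived binomial ring on $R$ is $\mathbb Z$.

## 1. Introduction

Let $\mathcal N$ be the $\infty$-category of connected nilpotent spaces whose integral homology groups are finitely generated.

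### Known results

Sullivan [S] showed that rational cochains give a fully faithful model for the rationalizations of spaces in $\mathcal N$. Mandell [M1] showed that $E_\infty$-cochains with coefficients in $\overline{\mathbb F}_p$ do the same for their $p$-completions. His theorem has been extended to chain coalgebras by Bachmann and Burklund [BB], and to more general $p$-complete coefficients by Burklund and Subramanian [BS].

The direct integral analogue fails. Mandell [M2] proved that $C^*(-;\mathbb Z)$ is faithful on $\mathcal N$ and distinguishes homotopy types, but is **not full**. For example, there are uncountably many homotopy classes of $E_\infty$-maps $C^*(S^3;\mathbb Z)\to C^*(S^2;\mathbb Z)$. Toën [T] obtained parallel results for cosimplicial commutative rings in his work on Grothendieck's schematization problem.

The known fully faithful integral cochain models add structure to remove the unwanted maps.

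- Yuan [Y] uses spherical cochains with trivialized Frobenius actions, for finite simply connected complexes.
- Horel [H] and Kubrak, Shuklin and Zakharov [KSZ], building on Ekedahl [Ek], use cosimplicial or derived binomial rings.
- Antieau [A] uses derived $\lambda$-rings with trivialized Adams operations.

The models of [H], [KSZ] and [A] agree by [AHKN].

### New results

We show that the extra structure is unnecessary once the coefficient ring is chosen correctly. To my knowledge, no such ring was previously known to exist.

**Theorem A.** *There is an integral domain $R$ such that, for every space $X$ and every $Y\in\mathcal N$, both maps*

$$\operatorname{Map}(X,Y)\to \operatorname{Map}_{E_\infty\text{-}R\text{-alg}}\big(C^*(Y;R),C^*(X;R)\big)\to \operatorname{Map}_{E_\infty\text{-rings}}\big(C^*(Y;R),C^*(X;R)\big)$$

*are equivalences. In particular, $\mathcal N^{\mathrm{op}}$ is equivalent to a full subcategory of $E_\infty$-ring spectra.*

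The next theorem determines which coefficient rings work.

**Theorem B.** *Let $k$ be a commutative ring. The functor $C^*(-;k)$ from $\mathcal N^{\mathrm{op}}$ to $E_\infty$-$k$-algebras is fully faithful if and only if both of the following hold.*

*(i) For every prime $p$, the sequence $0\to\mathbb F_p\to k/pk\xrightarrow{\,x\mapsto x-x^p\,}k/pk\to0$ is exact.*

*(ii) $\operatorname{Hom}(\mathbb Q,k)=0$, and $\operatorname{Ext}(\mathbb Q,\mathbb Z)\to\operatorname{Ext}(\mathbb Q,k)$ is bijective.*

The ring $\mathbb Z$ satisfies only (ii). The product of Witt rings $\mathbb W=\prod_pW(\overline{\mathbb F}_p)$ satisfies only (i). Our ring lies between them. It is a subring $R\subset\mathbb W$ with

$$R\cap\widehat{\mathbb Z}=\mathbb Z,\qquad R+\widehat{\mathbb Z}=\mathbb W .$$

These two equations imply (i) and (ii). A subgroup with these properties is easy to find; the point is to find one that is closed under multiplication. The construction uses the axiom of choice, and $R$ is not canonical.

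We also obtain an integral version of Mandell's characterization of cochain algebras. Here $P^0$ is the degree-zero power operation.

**Theorem C.** *An $E_\infty$-$R$-algebra $A$ is equivalent to $C^*(Y;R)$ for a simply connected $Y\in\mathcal N$ if and only if the following hold.*

*(C0) $H^iA=0$ for $i<0$ and for $i=1$, $H^0A=R$, and $H^2A$ is a torsion-free group.*

*(C1) For all $p$ and $i$, the vector space $H^i(A\otimes^{L}_{\mathbb Z}\mathbb F_p)$ over $R/pR=\overline{\mathbb F}_p$ is finite-dimensional, and $P^0$ acts bijectively on it.*

*(C2) Each $H^iA$ contains a finitely generated subgroup $L^i$ of Frobenius-fixed classes such that $L^i\otimes R\to H^iA$ is bijective.*

The Frobenius in (C2) is not extra data. Under (C1), it is a natural automorphism of the completion of $A$, constructed in §6.

**Theorem D.** *For every space $X$ and every derived commutative ring $A$, the space of derived ring maps $C^*(X;\mathbb Z)\to A$ is equivalent to the space of $E_\infty$-$\mathbb Z$-algebra maps. Hence Theorems A and B also hold with derived commutative rings in place of $E_\infty$-rings.*

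Coconnective derived rings are modelled by cosimplicial commutative rings [MM]. So the case $A=\mathbb Z$ proves a comparison that Toën proposed in the introduction of [T]. The case $A=R$ shows that his schematization $(Y\otimes\mathbb Z)^{\mathrm{uni}}$ satisfies

$$Y\simeq (Y\otimes\mathbb Z)^{\mathrm{uni}}(R)\qquad\text{for }Y\in\mathcal N,$$

and that schematization over $R$ is fully faithful on $\mathcal N$.

Finally, the ring $R$ gives new information about ordinary integral cochains.

**Corollary E.** *The functor $C^*(-;\mathbb Z)$ from $\mathcal N^{\mathrm{op}}$ to $E_\infty$-$\mathbb Z$-algebras has a left inverse as a functor of $\infty$-categories. Consequently:*

1. *Two diagrams in $\mathcal N$ of the same shape are equivalent if and only if their diagrams of integral $E_\infty$-cochains are equivalent.*
2. *For $Y\in\mathcal N$, the space $B\operatorname{Aut}(Y)$ is a retract of $B\operatorname{Aut}(C^*(Y;\mathbb Z))$.*
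3. *A connected space $X$ with arbitrary fundamental group and finitely generated higher homotopy groups is determined by $\pi_1X$ together with its coherent action on the $E_\infty$-algebra $C^*(\widetilde X;\mathbb Z)$.*

The main theorem of [M2] is statement 1 for a single space. Mandell and Toën construct retractions on morphisms that are natural for maps of spaces. A left inverse is also coherently compatible with composition of arbitrary $E_\infty$-maps.

Section 8 shows that neither nilpotence nor finite type can be dropped from Theorem A, whatever the coefficient ring.

## 2. Conventions and quoted results

We use cohomological grading, and $\otimes$ is the derived tensor product over $\mathbb Z$. Write $M/m=M\otimes\mathbb Z/m$, reserving $k/pk$ for the ordinary quotient of a ring. Put

$$QM=R\operatorname{Hom}(\mathbb Q,M),\qquad \widehat M=\prod_p\lim_r M/p^r .$$

There is a fibre sequence $QM\to M\to\widehat M$. We will use the following criterion.

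$(\ast)$ *A map $f$ in $D(\mathbb Z)$ is an equivalence if and only if $Qf$ and all the maps $f/p$ are equivalences.*

Indeed, if all $f/p$ are equivalences, then the cofibre of $f$ is rational, and $Q$ is the identity on rational complexes.

Let $\mathrm{CAlg}$, $\mathrm{DAlg}$ and $\mathrm{DBin}$ be the $\infty$-categories of $E_\infty$-$\mathbb Z$-algebras, derived commutative rings [Ra], and derived binomial rings [KSZ]. We write $A^X=\lim_XA=C^*(X;A)$. If the homology groups of $X$ are finitely generated and $k$ is a discrete ring, then $k\otimes\mathbb Z^X\simeq k^X$.

We use five results from [KSZ].

**(B1)** (§2.4.) The category $\mathrm{DBin}$ is presentable, has initial object $\mathbb Z$, and is monadic over $D(\mathbb Z)$ with free functor $\mathrm{LBin}$. The forgetful functors $\mathrm{DBin}\to\mathrm{DAlg}\to\mathrm{CAlg}$ preserve all limits and colimits. In particular, $\mathbb Z^X$ is naturally an object of $\mathrm{DBin}$.

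**(B2)** (§3.1; see also [T] and [H].) For $\pi$ finitely generated abelian and $n\ge1$, we have $\mathbb Z^{K(\pi,n)}\simeq \mathrm{LBin}((\pi[n])^\vee)$. That is, evaluation on the fundamental class gives
$$\operatorname{Map}_{\mathrm{DBin}}(\mathbb Z^{K(\pi,n)},B)\simeq\Omega^\infty(B\otimes\pi[n]).$$

**(B3)** (§§2.4 and 3.4.) If $V\in D(\mathbb Z)$ is rational, the natural maps between the free objects on $V$ in $\mathrm{CAlg}$, $\mathrm{DAlg}$ and $\mathrm{DBin}$ are equivalences.

**(B4)** (§3.2; see also [H].) For $Y\in\mathcal N$, the evaluation map $Y\to\operatorname{Map}_{\mathrm{DBin}}(\mathbb Z^Y,\mathbb Z)$ is an equivalence.

**(B5)** (§3.2.) An object $B\in\mathrm{DBin}$ has the form $\mathbb Z^Y$ with $Y\in\mathcal N$ simply connected if and only if all $H^iB$ are finitely generated, $H^iB=0$ for $i<0$ and $i=1$, $H^0B=\mathbb Z$, and $H^2B$ is torsion-free.

We also use the standard properties of $P^0$ on the cohomology of $E_\infty$-$\mathbb F_p$-algebras; see [M1] and [L, §2.2].

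- It is additive and compatible with looping.
- It is zero in negative degrees, the $p$-th power in degree $0$, and the identity on $H^*(X;\mathbb F_p)$.
- It is Frobenius-semilinear on $\overline{\mathbb F}_p$-algebras.
- It is represented by a class of weight $p$ in the free algebra. It therefore vanishes on the ideal of a trivial square-zero extension.

The last input is Mandell's presentation [M1, §6], also proved in [L, §2.2].

**(M)** Let $F$ be the free $E_\infty$-$\mathbb F_p$-algebra on a class $x$ of degree $n\geq2$. The fundamental class identifies $\mathbb F_p^{K(\mathbb Z/p,n)}$ with the pushout of

$$\mathbb F_p\xleftarrow{\;x\mapsto0\;}F\xrightarrow{\;x\mapsto x-P^0x\;}F .$$

## 3. The ring

Let $W_p=W(\overline{\mathbb F}_p)$ and $\mathbb W=\prod_pW_p$. Let $\sigma$ be the product of the Frobenius automorphisms. There is a standard exact sequence

$$0\to\widehat{\mathbb Z}\to\mathbb W\xrightarrow{\sigma-1}\mathbb W\to0. \tag{3.1}$$

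Put $\mathbb V=\mathbb W\otimes\mathbb Q\subset\prod_pW_p[1/p]$. This ring has the cardinality $\mathfrak c$ of the continuum. Its $\sigma$-fixed subring is the ring of finite adeles

$$\mathbb A=\widehat{\mathbb Z}\otimes\mathbb Q=\mathbb Q+\widehat{\mathbb Z}.$$

Call a $\mathbb Q$-subalgebra $S\subset\mathbb V$ *transverse* if $S\cap\mathbb A=\mathbb Q$ and each projection $S\to W_p[1/p]$ is injective.

**Lemma 3.1.** *Let $S$ be transverse with $|S|<\mathfrak c$, and let $z\in\mathbb V$ lie outside $S+\mathbb A$. Then $S[z+t]$ is transverse for some $t\in\widehat{\mathbb Z}$.*

*Proof.* Let $K_p\subset W_p[1/p]$ be the subfield generated by the $p$-components of $S$, $\sigma S$, $z$ and $\sigma z$. Fewer than $\mathfrak c$ elements of $W_p[1/p]$ are algebraic over $K_p$. We can therefore choose $t_p\in\mathbb Z_p$ transcendental over $K_p$. Put $t=(t_p)_p$.

Let $f\in S[T]$. If the $p$-component of $f(z+t)$ vanishes, then the $p$-component of $f$ vanishes by transcendence, so $f=0$. Hence the projections of $S[z+t]$ are injective.

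Now suppose that $f(z+t)\in\mathbb A$, and put $g(T)=f(z+T)$. Let $g^\sigma$ be obtained by applying $\sigma$ to the coefficients of $g$. Since $\sigma t=t$, we have

$$g(t)=\sigma(g(t))=g^\sigma(t).$$

The $p$-component of $g-g^\sigma$ has coefficients in $K_p$ and vanishes at $t_p$. So $g=g^\sigma$, and all coefficients of $g$ lie in $\mathbb A$.

Assume that $f=a_nT^n+a_{n-1}T^{n-1}+\cdots$ has degree $n\ge1$. The top two coefficients of $g$ are

$$a_n\qquad\text{and}\qquad na_nz+a_{n-1}.$$

The first lies in $S\cap\mathbb A=\mathbb Q$, so $na_n$ is a nonzero rational number. Dividing the second by $na_n$ gives $z\in S+\mathbb A$, a contradiction. Thus $f$ is constant, and $f(z+t)\in S\cap\mathbb A=\mathbb Q$. ∎

**Proposition 3.2.** *There is a subring $R\subset\mathbb W$ with the following properties.*

*(a) $R\cap\widehat{\mathbb Z}=\mathbb Z$ and $R+\widehat{\mathbb Z}=\mathbb W$. Thus there is an exact sequence*

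$$0\to\mathbb Z\to R\xrightarrow{\sigma-1}\mathbb W\to0. \tag{3.2}$$

*(b) $R/mR=\mathbb W/m\mathbb W$ for all $m\geq1$. Thus $R/pR=\overline{\mathbb F}_p$, $\widehat R=\mathbb W$, and $R$ is faithfully flat over $\mathbb Z$.*

*(c) $R$ is an integral domain, and its only ring endomorphism is the identity.*

*Proof.* Enumerate $\mathbb V=\{z_\alpha:\alpha<\mathfrak c\}$. We define an increasing chain of transverse algebras $S_\alpha$, starting with $S_0=\mathbb Q$ and taking unions at limit ordinals. If $z_\alpha\in S_\alpha+\mathbb A$, put $S_{\alpha+1}=S_\alpha$. Otherwise put $S_{\alpha+1}=S_\alpha[z_\alpha+t]$ with $t$ as in Lemma 3.1. The lemma applies because $|S_\alpha|\le\aleph_0+|\alpha|<\mathfrak c$.

The union $S$ of the chain is transverse, and $S+\mathbb A=\mathbb V$. Since $\mathbb Q\subset S$, we also have $S+\widehat{\mathbb Z}=\mathbb V$. Define

$$R=S\cap\mathbb W.$$

(a) We have $R\cap\widehat{\mathbb Z}=\mathbb Q\cap\widehat{\mathbb Z}=\mathbb Z$. Write $w\in\mathbb W$ as $s+a$ with $s\in S$ and $a\in\widehat{\mathbb Z}$. Then $s=w-a$ lies in $R$. The sequence (3.2) now follows from (3.1).

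(b) By (a), $\mathbb W/R\cong\widehat{\mathbb Z}/\mathbb Z$, which is uniquely divisible. This gives the first assertion. The others follow because $R$ is torsion-free.

(c) The ring $R$ embeds in each $W_p$, so it is a domain. By (b), an endomorphism $\tau$ of $R$ extends to a $\widehat{\mathbb Z}$-algebra endomorphism $\hat\tau=(\tau_p)_p$ of $\mathbb W$. By (a),

$$(\hat\tau-1)\mathbb W=(\tau-1)R\subset R .$$

Suppose $w\in\mathbb W$ is supported at a single prime $p$. Then $(\hat\tau-1)w$ is an element of $R$ whose components at the other primes vanish, so it is zero. Hence every $\tau_p$ is the identity. ∎

We fix such a ring $R$ for the rest of the paper.

## 4. The cofree derived binomial ring

By (B1) and the adjoint functor theorem, the forgetful functor $\mathrm{DBin}\to\mathrm{CAlg}$ has a right adjoint

$$\mathbb H:\mathrm{CAlg}\to\mathrm{DBin}.$$

Write $\epsilon:\mathbb HA\to A$ for the counit. The underived analogue of $\mathbb H$ is due to Elliott [El] and is used in [T]. We compute the two invariants of $\mathbb HA$ that appear in $(\ast)$.

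**Proposition 4.1.** *Let $A\in\mathrm{CAlg}$.*

*(a) The map $Q\epsilon:Q\mathbb HA\to QA$ is an equivalence.*

*(b) For every prime $p$ and every $i$, there is an exact sequence*

$$0\to\operatorname{coker}\big(1-P^0\mid H^{i-1}(A/p)\big)\to H^i(\mathbb HA/p)\xrightarrow{\ \epsilon\ }\ker\big(1-P^0\mid H^i(A/p)\big)\to0 .$$

*Proof.* (a) For every $n\in\mathbb Z$, the adjunctions and (B3) give

$$\operatorname{Map}_{D(\mathbb Z)}(\mathbb Q[n],\mathbb HA)\simeq\operatorname{Map}_{\mathrm{CAlg}}(\mathrm{LBin}(\mathbb Q[n]),A)\simeq\operatorname{Map}_{D(\mathbb Z)}(\mathbb Q[n],A).$$

The composite is induced by $\epsilon$.

(b) Put $E(A)=(\mathbb HA)/p$. The functor $E:\mathrm{CAlg}\to D(\mathbb Z)$ preserves limits. Put $B_n=\mathbb Z^{K(\mathbb Z/p,n)}$. By (B2),

$$\Omega^\infty(E(A)[n])\simeq\operatorname{Map}_{\mathrm{CAlg}}(B_n,A). \tag{4.1}$$

Under this equivalence, $\epsilon/p$ is evaluation on the fundamental class in $H^n(B_n/p)$.

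*Step 1: algebras over $\mathbb F_p$.* Let $A$ be an $E_\infty$-$\mathbb F_p$-algebra. The right side of (4.1) is then the space of $\mathbb F_p$-algebra maps $\mathbb F_p^{K(\mathbb Z/p,n)}\to A$. So (M) gives a natural fibre sequence

$$\Omega^\infty(E(A)[n])\to\Omega^\infty(A[n])\xrightarrow{1-P^0}\Omega^\infty(A[n]).$$

The first map is induced by the composite $e_A:E(A)\xrightarrow{\epsilon/p}A/p\to A$, where the last arrow is the action of $\mathbb F_p$. Choose $n\ge\max(2,i+2)$ and take homotopy groups. Since $P^0$ is compatible with looping, we get a natural exact sequence

$$0\to\operatorname{coker}(1-P^0\mid H^{i-1}A)\to H^iE(A)\xrightarrow{e_A}\ker(1-P^0\mid H^iA)\to0. \tag{4.2}$$

*Step 2: trivial extensions.* Let $A$ be an $E_\infty$-$\mathbb F_p$-algebra and let $A\oplus N$ be a trivial square-zero extension. The operator $1-P^0$ preserves the decomposition $H^*A\oplus H^*N$ and is the identity on $H^*N$. By (4.2), the map $E(A)\to E(A\oplus N)$ is an equivalence.

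*Step 3: reduction modulo $p$.* Let $A\in\mathrm{CAlg}$ be arbitrary. We claim that $E(A)\to E(A/p)$ is an equivalence.

As in [M2, §3], for each $r\ge1$ there is a pullback in $\mathrm{CAlg}$

$$\mathbb Z/p^{r+1}\simeq\mathbb Z/p^r\times_{\mathbb F_p\oplus\mathbb F_p[1]}\mathbb F_p ,$$

in which the map from $\mathbb F_p$ is the unit. To see this, model $\mathbb Z/p^r$ by the Koszul algebra $\mathbb Z\oplus\mathbb Zy$ with $dy=p^r$, and send $y$ to the generator of $\mathbb F_p[1]$. This map is surjective, and the pullback is the Koszul algebra generated by $py$.

Tensor this square with $A$ and apply $E$. By Step 2, the map $E(A/p^{r+1})\to E(A/p^r)$ is an equivalence. Hence $E(A_p)\simeq E(A/p)$, where $A_p=\lim_rA/p^r$.

Since $B_n[1/p]\simeq\mathbb Z[1/p]$, formula (4.1) shows that $E$ vanishes on $\mathbb Z[1/p]$-algebras. Applying $E$ to the fracture square

$$A\simeq A_p\times_{A_p[1/p]}A[1/p]$$

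gives $E(A)\simeq E(A_p)$. This proves the claim.

Now apply (4.2) to $A/p$. By naturality, the composite of $E(A)\to E(A/p)$ with $e_{A/p}$ is $\epsilon/p$. This proves (b). ∎

**Corollary 4.2.** *For a commutative ring $k$, the unit $\mathbb Z\to\mathbb Hk$ is an equivalence if and only if $k$ satisfies (i) and (ii) of Theorem B.*

*Proof.* The complex $k/p$ has cohomology only in degrees $-1$ and $0$. The operator $1-P^0$ is the identity in degree $-1$. In degree $0$ it is the map $x\mapsto x-x^p$ on $k/pk$.

By Proposition 4.1(b), the groups $H^0(\mathbb Hk/p)$ and $H^1(\mathbb Hk/p)$ are the kernel and cokernel of this map, and all other cohomology groups vanish. Since $\epsilon$ is unital, the map $\mathbb F_p\to\mathbb Hk/p$ is an equivalence exactly when (i) holds at $p$.

By Proposition 4.1(a), the map $Q\mathbb Z\to Q\mathbb Hk$ is an equivalence exactly when $Q\mathbb Z\to Qk$ is one. This is condition (ii). Now apply $(\ast)$. ∎

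As a check, take $k=\mathbb Z$. The same computation shows that the cofibre of $\mathbb Z\to\mathbb H\mathbb Z$ is $\widehat{\mathbb Z}[-1]$. This agrees with the extra profinite homotopy groups found in [M2].

## 5. Full faithfulness

**Proof of Theorem B.** For any space $X$ and any $Y\in\mathcal N$, we have

$$\operatorname{Map}_{\mathrm{CAlg}_k}(k^Y,k^X)\simeq\operatorname{Map}\big(X,\operatorname{Map}_{\mathrm{CAlg}}(\mathbb Z^Y,k)\big)\simeq\operatorname{Map}\big(X,\operatorname{Map}_{\mathrm{DBin}}(\mathbb Z^Y,\mathbb Hk)\big).$$

Under these equivalences, the map from $\operatorname{Map}(X,Y)$ is induced by

$$Y\xrightarrow{\ \sim\ }\operatorname{Map}_{\mathrm{DBin}}(\mathbb Z^Y,\mathbb Z)\to\operatorname{Map}_{\mathrm{DBin}}(\mathbb Z^Y,\mathbb Hk), \tag{5.1}$$

where the first arrow is an equivalence by (B4).

If (i) and (ii) hold, then (5.1) is an equivalence by Corollary 4.2. So $\operatorname{Map}(X,Y)\simeq\operatorname{Map}_{\mathrm{CAlg}_k}(k^Y,k^X)$ for every space $X$.

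Conversely, suppose the functor is fully faithful. Take $X$ to be a point and $Y=K(\mathbb Z,n)$. By (B2), the map $\Omega^\infty(\mathbb Z[n])\to\Omega^\infty(\mathbb Hk[n])$ is an equivalence for every $n\ge2$. Hence $\mathbb Z\simeq\mathbb Hk$, and Corollary 4.2 gives (i) and (ii). ∎

**Proof of Theorem A.** The ring $R$ satisfies (i) because $R/pR=\overline{\mathbb F}_p$. It satisfies (ii) by (3.2), because $Q\mathbb W=0$. So the first map in Theorem A is an equivalence by the preceding proof.

For the second map, note that $\operatorname{Map}_{\mathrm{CAlg}_R}(R^Y,R^X)$ is a fibre of the restriction map

$$\operatorname{Map}_{E_\infty\text{-rings}}(R^Y,R^X)\to\operatorname{Map}_{E_\infty\text{-rings}}(R,R^X)\simeq\operatorname{Map}\big(X,\operatorname{Map}_{E_\infty\text{-rings}}(R,R)\big).$$

Discrete commutative rings form a full subcategory of $E_\infty$-rings. The target is therefore contractible by Proposition 3.2(c). ∎

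**Proof of Corollary E.** Put $U(A)=\operatorname{Map}_{\mathrm{CAlg}}(A,R)$. By (5.1), the natural transformation $Y\to U(\mathbb Z^Y)$ is an equivalence on $\mathcal N$. So $U$, restricted to the full subcategory spanned by the algebras $\mathbb Z^Y$, is a left inverse. Statements 1 and 2 follow by applying $U$.

For statement 3, the universal cover $\widetilde X$ lies in $\mathcal N$. Its $\pi_1X$-action is a diagram of shape $B\pi_1X$ with colimit $X$. Apply statement 1 to this diagram. ∎

## 6. The essential image

Let $A$ be an $E_\infty$-$R$-algebra satisfying (C1). We first construct its Frobenius.

A finite-dimensional $\overline{\mathbb F}_p$-vector space with a bijective Frobenius-semilinear operator has a basis of fixed vectors. So $1-P^0$ is surjective on $H^i(A/p)$, and its kernel is an $\mathbb F_p$-form of $H^i(A/p)$. By Proposition 4.1(b), $\epsilon$ induces an isomorphism

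$$H^i(\mathbb HA/p)\otimes_{\mathbb F_p}\overline{\mathbb F}_p\cong H^i(A/p).$$

It therefore induces an equivalence of $\mathbb W$-algebras

$$(\mathbb HA\otimes\mathbb W)^\wedge\simeq\widehat A .$$

We define the *Frobenius* $\varphi$ of $\widehat A$ to be $1\otimes\sigma$. It is $\sigma$-semilinear, is natural in the $E_\infty$-$R$-algebra $A$, and induces $P^0$ on each $H^i(A/p)$. A class in $H^iA$ is *Frobenius-fixed* if its image in $H^i\widehat A$ is fixed by $\varphi$.

By (3.1), the fibre of $\varphi-1$ is $\widehat{\mathbb HA}$. By Proposition 4.1(a), we have $\mathbb HA\simeq A\times_{\widehat A}\widehat{\mathbb HA}$. Together these give a fibre sequence

$$\mathbb HA\xrightarrow{\ \epsilon\ }A\xrightarrow{\varphi-1}\widehat A. \tag{6.1}$$

The next theorem says that a binomial structure becomes a property after base change to $R$.

**Theorem 6.1.** *The functor $B\mapsto B\otimes R$ is an equivalence from the derived binomial rings with finitely generated cohomology groups onto the full subcategory of $E_\infty$-$R$-algebras satisfying (C1) and (C2).*

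*Proof.* The functor $-\otimes R:\mathrm{DBin}\to\mathrm{CAlg}_R$ has right adjoint $\mathbb H$. We check the unit and the counit.

*The unit.* Let $B$ have finitely generated cohomology groups, and let $\eta:B\to\mathbb H(B\otimes R)$ be the unit. The composite $\epsilon\eta$ is the natural map $B\to B\otimes R$. By (3.2), its cofibre is $B\otimes\mathbb W$.

This complex is the product of the shifts of its cohomology groups $H^iB\otimes\mathbb W$. Each of these is a finite sum of groups $\mathbb W$ and $\mathbb W/m\mathbb W$, so $Q(B\otimes\mathbb W)=0$. By Proposition 4.1(a), $Q\eta$ is an equivalence.

The identity of $B$ factors through $\epsilon:\mathbb HB\to B$. So Proposition 4.1(b) shows that $P^0=1$ on $H^*(B/p)$. It follows that $P^0$ acts as $1\otimes\mathrm{Frob}$ on

$$H^i((B\otimes R)/p)=H^i(B/p)\otimes_{\mathbb F_p}\overline{\mathbb F}_p .$$

Thus $1-P^0$ is surjective with kernel $H^i(B/p)$. By Proposition 4.1(b), $\eta/p$ is an equivalence. By $(\ast)$, so is $\eta$.

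This proves full faithfulness. The computation also shows that $B\otimes R$ satisfies (C1). By (6.1), it satisfies (C2) with $L^i=H^iB$.

*The counit.* Let $A$ satisfy (C1) and (C2), and put $L=\bigoplus_iL^i[-i]$. Since $\mathbb Z$ has global dimension one, the inclusions $L^i\subset H^iA$ are induced by a map $L\to A$ in $D(\mathbb Z)$. By (C2), the resulting map $L\otimes R\to A$ is an equivalence of $R$-modules. Completing gives

$$H^i\widehat A=L^i\otimes\mathbb W .$$

On this group $\varphi$ is $\sigma$-semilinear and fixes $L^i$, so it equals $1\otimes\sigma$. The second map of (6.1) therefore induces

$$1\otimes(\sigma-1):L^i\otimes R\to L^i\otimes\mathbb W$$

on cohomology. By (3.2) and the flatness of $\mathbb W$, this map is surjective with kernel $L^i$. Hence $\epsilon$ maps $H^i(\mathbb HA)$ isomorphically onto $L^i$. So $\mathbb HA$ has finitely generated cohomology groups, and the counit $\mathbb HA\otimes R\to A$ is an equivalence. ∎

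**Proof of Theorem C.** Since $R$ is faithfully flat over $\mathbb Z$, condition (C0) for $B\otimes R$ is equivalent to the corresponding conditions on $B$ in (B5). Combine (B5) with Theorem 6.1. ∎

## 7. Derived commutative rings

Let $\Lambda:\mathrm{CAlg}\to\mathrm{DAlg}$ be the left adjoint of the forgetful functor. Let $\Lambda_k$ be its analogue over a ring $k$. These functors commute with base change, because their right adjoints commute with restriction of scalars.

We need the cosimplicial counterpart of (M). The idea goes back to Kříž [K]; see [BS] for a general comparison of perfect algebras in characteristic $p$.

**Lemma 7.1.** *Let $K=K(\mathbb Z/p,n)$ with $n\ge2$. The counit $\Lambda_{\mathbb F_p}(\mathbb F_p^K)\to\mathbb F_p^K$ is an equivalence.*

*Proof.* In this proof, undecorated tensor products are over $\mathbb F_p$. Let $K_\bullet$ be the simplicial vector space corresponding to $\mathbb F_p[n]$ under Dold–Kan. Let $V^\bullet$ be its dual, and put $G^\bullet=\operatorname{Sym}V^\bullet$.

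Derived symmetric powers commute with finite totalizations [Ra, §4.2]. Totalization of cosimplicial vector spaces is exact and commutes with direct sums, filtered colimits and tensor products. In particular, $G=\operatorname{Tot}G^\bullet$ is the free derived $\mathbb F_p$-algebra on a class $x$ of degree $n$.

Let $\wp:G^\bullet\to G^\bullet$ be the ring map given by $v\mapsto v-v^p$ on $V^\bullet$. The quotient of $G^m$ by the ideal generated by $\wp(V^m)$ is the ring of functions on $K_m$. We claim that the induced map

$$\mathbb F_p\otimes_{G,\wp}G\to\mathbb F_p^K \tag{7.1}$$

is an equivalence.

Choose a basis of $V^m$. As a module over itself through $\wp$, the ring $G^m$ is free on the *reduced* monomials, meaning those with all exponents less than $p$. Filter it by the submodules generated by polynomials of degree at most $j$. The relation $v^p=v-\wp(v)$ shows that the $j$-th submodule is free on the reduced monomials of degree at most $j$.

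The $j$-th graded piece is therefore naturally $G^m\otimes T_j^m$, where $T_j^m$ is the degree-$j$ part of $\operatorname{Sym}(V^m)/(v^p:v\in V^m)$. The space $T_j^m$ is also the $j$-th graded piece of the degree filtration on functions on $K_m$.

After totalization, the graded pieces are the modules $G\otimes\operatorname{Tot}T_j^\bullet$. So (7.1) is an equivalence on the graded pieces of exhaustive filtrations indexed by $j\geq0$. This proves the claim.

Next, $V^m=0$ for $m<n$ and $V^n=\mathbb F_px$. So the weight-$p$ part of $H^nG$ is spanned by the class of the cocycle $x^p\in G^n$. Both this class and $P^0x$ have weight $p$ and map to the fundamental class $\iota\ne0$ of $K$. They are therefore equal, and $\wp$ sends $x$ to $x-P^0x$.

It follows that applying $\Lambda_{\mathbb F_p}$ to the pushout (M) gives the source of (7.1). Both the counit and (7.1) are determined by $\iota$ together with a nullhomotopy of $\iota-P^0\iota$. Such a nullhomotopy is unique up to homotopy, because $H^{n-1}(K;\mathbb F_p)=0$. So the two maps are homotopic. ∎

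**Proof of Theorem D.** We show more generally that the counit $\Lambda B\to B$ is an equivalence for every $B\in\mathrm{DBin}$. Taking $B=\mathbb Z^X$ then gives the first assertion.

By (B1), the objects $B$ with this property are closed under colimits. The category $\mathrm{DBin}$ is generated under colimits by free objects. The category $D(\mathbb Z)$ is generated under colimits by the complexes $\mathbb Q[-n]$ and $\mathbb Z/p[-n-1]$, for all $n\ge2$ and all primes $p$. It therefore suffices to treat the free objects on these complexes.

For $\mathrm{LBin}(\mathbb Q[-n])$, the assertion follows from (B3). By (B2), we have $\mathrm{LBin}(\mathbb Z/p[-n-1])\simeq\mathbb Z^{K(\mathbb Z/p,n)}$. For this ring, the counit is an equivalence after inverting $p$, since both sides become $\mathbb Z[1/p]$. It is an equivalence modulo $p$ by Lemma 7.1. Hence it is an equivalence.

We conclude that $\operatorname{Map}_{\mathrm{DAlg}}(\mathbb Z^Y,k)\simeq\operatorname{Map}_{\mathrm{CAlg}}(\mathbb Z^Y,k)$. The proofs of Theorems A and B now apply unchanged to derived commutative rings. ∎

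## 8. The hypotheses on spaces

Nilpotence cannot be dropped from Theorem A, since there are noncontractible acyclic finite complexes. Without nilpotence, the cochains recover the Bousfield–Kan completion $\mathbb Z_\infty X$. Horel [H] proved the binomial counterpart of this statement.

**Proposition 8.1.** *If $X$ is connected with finitely generated homology groups, then $\operatorname{Map}_{\mathrm{CAlg}_R}(R^X,R)\simeq\mathbb Z_\infty X$.*

*Proof.* Let $X\to X^\bullet$ be the Bousfield–Kan $\mathbb Z$-resolution [BK], so that $\mathbb Z_\infty X=\operatorname{Tot}X^\bullet$. Each $X^m$ is a connected generalized Eilenberg–MacLane space with finitely generated homotopy groups, so it lies in $\mathcal N$.

The resolution acquires an extra codegeneracy on integral chains. Hence $\operatorname{colim}_{\Delta^{\mathrm{op}}}\mathbb Z^{X^\bullet}\simeq\mathbb Z^X$ in $D(\mathbb Z)$, and therefore also in $\mathrm{CAlg}$. Mapping into $R$ and applying Theorem A to each term gives $\operatorname{Tot}X^\bullet$. ∎

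The finite type hypothesis cannot be dropped either, for any coefficient ring.

**Proposition 8.2.** *There is no commutative ring $k$ for which $C^*(-;k)$ is fully faithful from all simply connected spaces to $E_\infty$-$k$-algebras.*

*Proof.* Suppose $k$ is such a ring. The necessity part of Theorem B used only simply connected spaces, so $k$ satisfies (ii). Thus $Qk=N[-1]$, where

$$N=\operatorname{Ext}(\mathbb Q,k)\cong\operatorname{Ext}(\mathbb Q,\mathbb Z)\cong\widehat{\mathbb Z}/\mathbb Z$$

is an infinite-dimensional rational vector space. As the fibre of $k\to\widehat k$, the complex $Qk$ is a rational nonunital $E_\infty$-$k$-algebra.

Let $X=K(\mathbb Q,3)$, the rational $3$-sphere. Its reduced integral chain complex is $\mathbb Q[3]$, so its reduced cochains with coefficients in $\widehat k$ vanish. Hence the augmentation ideal of $k^X$ is

$$\widetilde C^*(X;Qk)\simeq\widetilde C^*(S^3;\mathbb Q)\otimes_{\mathbb Q}Qk .$$

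The first factor is a trivial square-zero nonunital algebra, so the tensor product is one as well. Thus $k^X$ is the trivial square-zero extension $k\oplus N[-4]$.

Every $k$-linear endomorphism of $N$ therefore comes from an algebra endomorphism of $k^X$. By fullness, it comes from a self-map of $K(\mathbb Q,3)$, so it is multiplication by a rational number.

In particular, each element of $k$ acts on $N$ as a rational number. Then every $\mathbb Q$-linear endomorphism of $N$ is $k$-linear, and hence scalar. This contradicts $\dim_{\mathbb Q}N>1$. ∎
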